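\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ran}{Ran}

\title{Propagation of smallness and conformal capacity\\ for almost every Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the sets from which smallness propagates for a typical Schr\"odinger operator in $\R^d$. Start from any operator with Lipschitz principal part and bounded potential, and add an arbitrarily small random potential of class $C^k$. Almost surely, and for all compact sets $E$ at once, smallness of $|u|+|\nabla u|$ on $E$ propagates with a H\"older rate if and only if $E$ has positive conformal capacity. For a set fixed in advance, the same criterion holds for $|u|$ alone. The thresholds $d-2$ and $d-1$ on the Hausdorff dimension, which are optimal among all operators, thus fall to zero for almost all of them. For $d\ge3$ we also prove that the heat equation with almost every potential is observable in any time from any prescribed set of positive lower box dimension, for instance a segment.
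\end{abstract}

\small\tableofcontents\normalsize

\section{Introduction}

We consider real solutions of
\begin{equation}\label{eq:H}
Hu:=-\dv(A(x)\nabla u)+V(x)u=0,\qquad x\in\Omega,
\end{equation}
where $\Omega\subset\R^d$ is a bounded domain, $d\ge2$, the matrix $A$ is symmetric, uniformly elliptic and Lipschitz, and $V$ is bounded. Let $\cK\subset\Omega$ be compact with nonempty interior. The basic problem in propagation of smallness is to describe the sets $E$ for which there are $C>0$ and $\alpha\in(0,1)$ such that every bounded solution satisfies
\begin{equation}\label{eq:P0}
\sup_{\cK}|u|\le C\Big(\sup_E|u|\Big)^{\alpha}\Big(\sup_\Omega|u|\Big)^{1-\alpha},
\end{equation}
or at least
\begin{equation}\label{eq:P1}
\sup_{\cK}|u|\le C\Big(\sup_E\,(|u|+|\nabla u|)\Big)^{\alpha}\Big(\sup_\Omega|u|\Big)^{1-\alpha}.
\end{equation}

When $V=0$, Logunov and Malinnikova \cite{LM18} proved \eqref{eq:P0} for sets of Hausdorff dimension larger than $d-1$. Le Balc'h and Martin \cite{LBM} extended this to bounded potentials, and Malinnikova and Zhu \cite{MZ} treated singular potentials and sets of positive measure. For gradients, it was asked in \cite{LM18} whether dimension larger than $d-2$ is enough. This was proved by Foster and Gallegos \cite{FG} for harmonic functions and by Teng, Wang and Zhu \cite{TWZ} for Lipschitz coefficients. The functions $x_1$ and $x_1x_2$ show that neither threshold can be lowered in a statement valid for all operators and all sets. To our knowledge, no necessary and sufficient condition on $E$ is available for non-analytic equations in dimension $d\ge3$.

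Our first aim is to give such a condition for almost every potential. It turns out that the thresholds $d-1$ and $d-2$ come from exceptional operators. The typical criterion is that $E$ has positive capacity in $W^{1,d}$, and this holds for all sets of positive dimension and for many sets of dimension zero. For $d=2$ it is the condition of positive logarithmic capacity, familiar from the two constants theorem for holomorphic functions.\medskip

The main application of \eqref{eq:P0} and \eqref{eq:P1} is the control of the heat equation by the method of Lebeau and Robbiano \cite{LR}. Observability from sets of small codimension is due to Burq and Moyano \cite{BM}, and to \cite{LBM} in the presence of a bounded potential. For the Laplacian, Green, Le Balc'h, Martin and Orsoni \cite{GLMO} reached every dimension larger than $d-1$; see \cite{HWW} for logarithmic Hausdorff contents. Nodal sets of eigenfunctions show that $d-1$ is optimal. Below this threshold special examples are known: Dolecki's points on an interval \cite{Dol}, and the product sets of \cite{GLMO}. The latter paper asks whether simple curves can be observation sets.

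Our second aim is to show that, for $d\ge3$, every prescribed set of positive dimension is an observation set for almost every time-independent potential.

\section{Main results}

The matrix $A$ is defined on $\R^d$, and we fix an arbitrary $V_0\in L^\infty(\R^d;\R)$. Let $\mathcal D$ be the family of half-open dyadic cubes $Q$ of side $\ell(Q)\le1$. Fix a nonzero $\phi\in C_c^\infty((0,1)^d)$ with $0\le\phi\le1$, and let $\phi_Q$ be $\phi$ transported to $Q$ by a translation and a dilation. Given any $\varepsilon,\sigma>0$, we set
\begin{equation}\label{eq:V}
V=V_0+\varepsilon\sum_{Q\in\mathcal D}\ell(Q)^\sigma\,\xi_Q\,\phi_Q,
\end{equation}
where the $\xi_Q$ are independent and uniform on $[-1,1]$. The perturbation is $O(\varepsilon)$ in $C^k$ for every integer $k<\sigma$. Since $V_0$ is arbitrary, almost sure statements about \eqref{eq:V} are statements about almost every potential, in the spirit of prevalence \cite{HSY}. We denote by $M_0\ge1$ a deterministic bound for $|V|$.

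The conformal capacity of a compact set $E$ is
\[
\Capa(E)=\inf\Big\{\int_{\R^d}|\nabla f|^d+|f|^d\ ;\ f\in C_c^\infty(\R^d),\ f\ge1\text{ on }E\Big\}.
\]
It is positive if $E$ has positive Hausdorff dimension, and more generally if $E$ has positive Hausdorff measure for the gauge $(\log 1/r)^{-\beta}$ with some $\beta>d-1$ \cite[Section 5.1]{AH}.

\subsection{Propagation of smallness}

\begin{theorem}\label{thm:main}
Let $d\ge2$. There is a deterministic constant $C_0$ such that the following holds, with
\[
\alpha(E)=\exp\big(-C_0\Capa(E)^{-1/(d-1)}\big).
\]
\begin{enumerate}[label=(\roman*)]
\item Almost surely, there is $C$ such that \eqref{eq:P1} holds with $\alpha=\alpha(E)$ for every compact $E\subset\cK$ with $\Capa(E)>0$ and every bounded solution of \eqref{eq:H}.
\item Let $E\subset\cK$ be compact with $\Capa(E)>0$. Almost surely, there is $C$ such that \eqref{eq:P0} holds with $\alpha=\alpha(E)$ for every bounded solution of \eqref{eq:H}.
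\item Let $V$ be any potential with $|V|\le M_0$ and let $E\subset\cK$ be compact and nonempty. If \eqref{eq:P1} holds for some $C$ and $\alpha\in(0,1)$ and all bounded solutions, then $\alpha\le C_0\Capa(E)^{1/(d-1)}$. In particular $\Capa(E)>0$.
\end{enumerate}
\end{theorem}

The quantifiers in (ii) cannot be exchanged, because of nodal sets. The exceptional potentials cannot be removed, as the Laplacian shows. We do not know the exact dependence of the best exponent on the capacity.

Transversality arguments such as those of \cite{Uhl} deal with one solution at a time, or with countably many. Here all solutions must be treated together and quantitatively. We argue in three steps.\medskip

\textbf{Counting solutions.} At precision $e^{-L}$ there are only $e^{CL^d}$ bounded solutions. A property of solutions which fails with probability much smaller than $e^{-CL^d}$ therefore holds for all of them.\medskip

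\textbf{The price of a zero.} Suppose that a solution decreases by the factor $e^{-m}$ from a ball to a smaller concentric ball. This forces about $m^{d-1}$ linear functionals to be of relative size $e^{-m}$. We show that these functionals can be moved independently by variations of $V$ whose first order effect on the solution vanishes outside the ball. The decrease then has probability about $e^{-cm^d}$, and the probabilities attached to different balls multiply.\medskip

\textbf{Capacity.} The two previous steps give a bound of the form $\sum m^d\le CL^d$ over a tree of balls. This is a discrete $W^{1,d}$ estimate for $\log|u|$, and it is dual to Wolff's description of the capacity.\medskip

The necessity part is a pigeonhole argument. It is modelled on the classical relation between capacity and Kolmogorov entropy for holomorphic functions, surveyed in \cite{Zak}.

\subsection{Spectral estimates and applications}

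Let now $d\ge3$, let $\Omega$ be smooth, and let $H=-\Delta+V$ with Dirichlet conditions and $V$ as in \eqref{eq:V}. Write $\Pi_\Lambda=1_{(-\infty,\Lambda]}(H)$. A compact set $E$ has \emph{positive lower box dimension} if, for some $\delta>0$ and all small $r$, it contains at least $r^{-\delta}$ points at mutual distances at least $r$. This includes all sets of positive Hausdorff dimension, and countable sets such as $\{x_0\}\cup\{x_0+e/k\,;\,k\ge1\}$ with $e\neq0$.

For an observation functional $\cO$, consider the spectral estimate
\begin{equation}\label{eq:spec}
\|u\|_{L^2(\Omega)}\le e^{C\sqrt\Lambda\log\Lambda}\int_0^{C\Lambda^{-1/2}\log\Lambda}\cO(e^{-tH}u)\,dt\qquad\forall\Lambda\ge2,\ \forall u\in\Ran\Pi_\Lambda,
\end{equation}
and the observability inequality
\begin{equation}\label{eq:obs}
\|e^{-TH}y_0\|_{L^2(\Omega)}\le e^{\frac CT\log^2\frac2T}\int_0^T\cO(e^{-tH}y_0)\,dt\qquad\forall T\in(0,1),\ \forall y_0\in L^2(\Omega).
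\end{equation}

\begin{theorem}\label{thm:heat}
Let $d\ge3$. The following holds with constants $C$ depending on $V$ and $E$.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, \eqref{eq:spec} and \eqref{eq:obs} hold with $\cO(g)=\sup_E(|g|+|\nabla g|)$ for every compact $E\subset\Omega$ of positive lower box dimension.
\item Let $E\subset\Omega$ be compact and of positive lower box dimension. Almost surely, \eqref{eq:spec} and \eqref{eq:obs} hold with $\cO(g)=\sup_E|g|$.
\end{enumerate}
\end{theorem}

By the duality argument of \cite[Section 5]{BM}, part (ii) gives null-controllability of $\partial_ty+Hy=h$ in any time, with controls $h(t)$ that are measures carried by $E$. Compared with the spectral estimates of \cite{BM,LBM} for large sets, \eqref{eq:spec} loses a logarithm and uses a short time interval instead of a single time. We do not know whether these two features can be removed.

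\section{Proof of propagation of smallness}

Unless stated otherwise, the constants $c,C$ are deterministic. They may depend on $d$, $\Omega$, $\cK$, $M_0$, $\varepsilon$, $\sigma$, $\phi$ and the bounds on $A$. We write $M_u(x,r)=\sup_{B(x,r)}|u|$.

Fix $r_0\in(0,1)$ so small that, on every ball of radius at most $8r_0$, the Dirichlet Green operator $G_0$ of $-\dv A\nabla$ has norm at most $1/(4M_0)$ on $L^\infty$. On such a ball $H$ has the Green operator
\begin{equation}\label{eq:born}
G_V=\sum_{k\ge0}(-G_0V)^kG_0,
\end{equation}
and the solution $\varphi$ with boundary value $1$ satisfies $1/2\le\varphi\le2$. As in \cite{LBM}, division by $\varphi$ turns \eqref{eq:H} into $\dv(\varphi^2A\nabla v)=0$. We use the interior $C^{1,\theta}$ estimates for all $\theta<1$, and three known results.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Inequality \eqref{eq:P0} holds on any bounded domain for measurable $E\subset\cK$, with $C$ and $\alpha$ depending on $E$ only through a positive lower bound for $|E|$ (\cite[Theorem 2.1]{LM18}, \cite[Theorem 2.1]{LBM}). By scaling, if $u$ is a solution in $B(x,2r)$, $r\le 1$, $N\ge1$ and $M_u(x,2r)\le e^NM_u(x,r)$, then $|u|\ge e^{-CN}M_u(x,r)$ on three quarters of $B(x,r)$ in measure.
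\item\label{F2} If $u$ is a solution in $B(x,4r)$, $r\le r_0$, $N\ge1$ and $M_u(x,4r)\le e^NM_u(x,r)$, then $M_u(y,2s)\le e^{CN}M_u(y,s)$ for all $y\in B(x,r)$ and $s\le r$. This follows from the three balls inequality and the almost monotonicity of the frequency \cite{GL,LM20}.
\item\label{F3} Put $q=d/(d-1)$ and $\cE(\mu)=\sum_{Q\in\mathcal D}\mu(Q)^q$. The infimum $\cE(E)$ of $\cE(\mu)$ over probability measures on a compact set $E$ is comparable to $\Capa(E)^{-1/(d-1)}$. This is Wolff's inequality combined with the dual definition of capacity (\cite{HW}, \cite[Sections 2.5 and 4.5]{AH}).
\end{enumerate}

\subsection{Counting solutions}

The proof of the next lemma uses the determinant argument of Li and Wang \cite{LW}.

\begin{lemma}\label{lem:entropy}
Let $r\le r_0$ and $L\ge0$. The solutions in $B(x,r)$ with $|u|\le1$ can be divided into at most $e^{C(1+L)^d}$ classes, each of diameter at most $e^{-L}$ in $L^\infty(B(x,3r/4))$.
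\end{lemma}

\begin{proof}
Rescale to the unit ball and consider $v=u/\varphi$. On solutions modulo constants put $\mathfrak q_t(v)=\int_{B(0,t)}\varphi^2A\nabla v\cdot\nabla v$ for $4/5\le t\le9/10$. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of the compact form $\mathfrak q_{4/5}$ relative to $\mathfrak q_{9/10}$.

Suppose that $v|_{\partial B(0,t)}$ contains no spherical harmonic of degree $1,\dots,l$. Comparing $v$ with the harmonic extension of its trace gives
\[
\mathfrak q_t(v)\le\frac C{l+1}\int_{\partial B(0,t)}|\nabla v|^2\le\frac{C}{l+1}\,\partial_t\mathfrak q_t(v).
\]
With at most $n$ linear conditions we can achieve $l+1\ge cn^{1/(d-1)}$. On the span of the first $2n$ eigenvectors we thus have $\partial_t\log\det\mathfrak q_t=\operatorname{tr}(\mathfrak q_t^{-1}\partial_t\mathfrak q_t)\ge cn^{d/(d-1)}$. Integration in $t$ gives $\lambda_{2n}\le\exp(-cn^{1/(d-1)})$.

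If $|u|\le1$, then $\mathfrak q_{9/10}(v)\le C$. By Poincar\'e's inequality and interior estimates, $u$ is within $e^{-L}/4$ in $L^\infty(B(0,3/4))$ of a fixed space of dimension at most $C(1+L)^{d-1}$. It remains to cover a ball of radius $2$ in that space by balls of radius $e^{-L}/4$.
\end{proof}

\begin{lemma}\label{lem:slow}
Let $\omega$ be a bounded domain and $B\subset\omega$ a ball. For $m\ge1$ there is a space $S$ of solutions in $\omega$, of dimension $\lceil m^{d-1}\rceil$, such that $\sup_\omega|s|\le e^{Cm}\sup_B|s|$ for all $s\in S$. Here $C$ depends only on $\omega$, $B$ and the bounds on $A$ and $V$.
\end{lemma}

\begin{proof}
Let $\omega\subset B(0,R)$. Change the coefficients outside $B(0,R+1)$ so that $H=-\Delta$ outside $B(0,R+2)$. Take $|z|=R+6$ and $\chi\in C_c^\infty(B(z,3))$ equal to $1$ on $\overline B(z,2)$. Consider the functions
\[
p(y)=\sum_{1\le l\le n}|y-z|^{2-d-l}\,Y_l\Big(\frac{y-z}{|y-z|}\Big),
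\]
with $Y_l$ a spherical harmonic of degree $l$, and let $\|p\|$ be the norm in $L^2(\partial B(z,1))$. Put $f=-[\Delta,\chi]p$. We require $f$ to be orthogonal to the Dirichlet eigenfunctions of $H$ in $B(0,R+12)$ with eigenvalues in $[-1,1]$. These are at most $C$ conditions, so a space of dimension $\lceil m^{d-1}\rceil$ remains for some $n\le Cm$.

Solve $Hw=f$ with $\|w\|_2\le\|f\|_2$ and put $s=\chi p-w$. This is a solution away from $z$, and $|s|\le C^n\|p\|$ on $B(0,R+11)\setminus B(z,1/2)$. Since $w$ is harmonic in $B(z,2)$, expanding $s$ on the spheres of radii $1$ and $2$ shows that $\sup_{1\le|y-z|\le2}|s|\ge c\|p\|$. By \ref{F1}, $\sup_B|s|\ge e^{-Cn}\|p\|$.
\end{proof}

\subsection{Localized variations and a small ball estimate}

Put $\gamma=\sigma+d+1$. A \emph{$K$-variation in a ball $B$} is a function
\[
w=\sum_{Q\in\mathcal D,\ Q\subset B}\beta_Q\phi_Q\qquad\text{with }|\beta_Q|\le K\ell(Q)^\gamma.
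\]
Replacing $V$ by $V+tw$ changes a solution $u$, to first order, by $-t\psi$ with $H\psi=wu$. We now show that $\psi$ can be prescribed near a point and at the same time have compact support.

\begin{lemma}\label{lem:var}
Let $r\le r_0$ and $N\ge1$. Let $u\ne0$ be a solution in $B(x,4r)$ with $M_u(x,4r)\le e^NM_u(x,r)$, and let $s$ be a bounded solution in $B(x,r)$. There are a continuous $\psi\in H^1(\R^d)$ and a $K$-variation $w$ in $B(x,r)$ such that
\[
H\psi=wu,\qquad \psi=s\ \text{in }B(x,r/4),\qquad\psi=0\ \text{outside }B(x,r),
\]
with $K=e^{CN}r^{-\gamma-2}M_s(x,r)/M_u(x,r)$.
\end{lemma}

\begin{proof}
Rescale the equation and the dyadic grid so that $x=0$ and $r=1$, and assume $M_u(0,1)=M_s(0,1)=1$. Let $\mathcal U=\{1/4<|y|<1\}$. We claim that every bounded solution $h$ in $\mathcal U$ satisfies
\begin{equation}\label{eq:dual}
\sup_{1/2\le|y|\le3/4}|h|\le e^{CN}\sup_{Q\subset\mathcal U}\ \ell(Q)^\gamma\Big|\int hu\phi_Q\Big|.
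\end{equation}
By \ref{F2}, $M_u(y,\rho)\ge\rho^{C_1N}$ for $y\in\mathcal U$ and $\rho\le1/8$. Put $k=\gamma+d+C_1$ and $\delta(y)=\operatorname{dist}(y,\partial\mathcal U)$. Choose $y$ maximizing $\delta^{kN}|h|$, and put $\rho=\delta(y)/4$. Then $|h|\le2^{kN}|h(y)|$ on $B(y,2\rho)$. By \ref{F1} and \ref{F2}, there is one point $z\in B(y,\rho)$ at which both
\[
|h(z)|\ge e^{-CN}|h(y)|\qquad\text{and}\qquad |u(z)|\ge e^{-CN}M_u(y,2\rho).
\]
By the gradient estimate, $h$ and $u$ keep their signs and half of these values on some cube $Q\subset\mathcal U$ with $\ell(Q)\ge e^{-CN}\rho$. Hence
\[
\ell(Q)^\gamma\Big|\int hu\phi_Q\Big|\ge e^{-CN}\rho^{\gamma+d+C_1N}|h(y)|\ge e^{-CN}\delta(y)^{kN}|h(y)|.
\]
Since $\delta\ge1/4$ on $\{1/2\le|y|\le3/4\}$, this proves \eqref{eq:dual}.

Take $\chi\in C_c^\infty(B(0,3/4))$ equal to $1$ on $B(0,1/2)$. Then $g=H(\chi s)$ is bounded by $C$ and supported in $\{1/2\le|y|\le3/4\}$. By \eqref{eq:dual} and the Hahn--Banach theorem in $c_0$, there is $w=\sum_{Q\subset\mathcal U}b_Q\ell(Q)^\gamma\phi_Q$ with $\sum|b_Q|\le e^{CN}$ such that $f=wu-g$ is orthogonal to all bounded solutions in $\mathcal U$.

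Let $G_V$ be the Green operator of $B(0,4)$. If $\zeta$ is a test function supported outside $\overline{\mathcal U}$, then $G_V\zeta$ is such a solution, so $\int\zeta\,G_Vf=0$. Thus $G_Vf$ vanishes outside $\mathcal U$, and we take $\psi=\chi s+G_Vf$.
\end{proof}

The next lemma combines the area formula with B\'ezout's theorem, as in quantitative versions of Sard's theorem \cite{YC}. Let $L$ be a large integer. Call a real function $F$ of the potential \emph{tame} if $F=\sum_{k\ge0}F_k$, where $F_k$ is a continuous polynomial of degree at most $k$ on $L^\infty$ and
\[
|F_k(V)|+\|DF_k(V)\|\le e^L(3/4)^k\qquad\text{whenever }|V|\le M_0.
\]

\begin{lemma}\label{lem:ball}
Let $B\subset\Omega$ be a ball, and condition on all $\xi_Q$ with $Q\not\subset B$. Let $n\le L^{d+3}$, and for $1\le a\le n$ let $F^a$ be tame, $\epsilon_a\ge e^{-L}$ and $0<K_a\le e^L$. Let $\mathcal A$ be the event that $|F^a(V)|\le\epsilon_a$ for all $a$ and that there are $K_b$-variations $w_b$ in $B$ with
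\[
\big|\det\big(DF^a(V)w_b\big)_{a,b}\big|\ge1 .
\]
If $L$ is large, then $\mathbb P(\mathcal A)\le\prod_aL^{d+6}\epsilon_aK_a$.
\end{lemma}

\begin{proof}
Truncate the series $F^a$ at the degree $\Delta=L^{d+5}$, and call the result $P^a$. The entries of the matrix are $O(e^{2L})$, so the determinant changes by at most $n\,n!\,(Ce^{2L})^n(3/4)^\Delta\le1/2$. Also $|P^a|\le2\epsilon_a$ on $\mathcal A$. View $P^a$ as a function of the $\xi_Q$. By multilinearity, we have on $\mathcal A$
\[
\frac12\le\sum_{Q_1,\dots,Q_n\subset B}\ \prod_b\frac{K_b\,\ell(Q_b)^{d+1}}{\varepsilon}\ \Big|\det\Big(\frac{\partial P^a}{\partial\xi_{Q_b}}\Big)\Big| .
\]
Only distinct cubes contribute. Fix them, and freeze all the other variables. Then $P$ is a polynomial map on $\R^n$ of degree at most $\Delta$, so each value has at most $\Delta^n$ nondegenerate preimages. By the area formula, the expectation of the last determinant over $\{|P^a|\le2\epsilon_a\ \forall a\}$ is at most $\prod_a2\Delta\epsilon_a$. Since $\sum_{Q\subset B}\ell(Q)^{d+1}\le C$, the lemma follows.
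\end{proof}

Note that the variations $w_b$ may depend on $V$. The events used below are projections of Borel sets, so they are measurable for the completed probability.

\subsection{Two almost sure estimates}

Fix $\varrho\le r_0$ with $8\varrho<\operatorname{dist}(\cK,\partial\Omega)$ and $x_0\in\cK$. Write $B_k=B(x_0,k\varrho)$. In this part $u$ is a nonzero solution in $B_8$ with $|u|\le1$.\medskip

\textbf{A net of solutions.} Condition on the $\xi_Q$ with $Q\not\subset B_2$. This fixes $V$ outside $B_2$. Let $\chi\in C_c^\infty(B_5)$ equal $1$ on $B_4$, and let $G_V$ be the Green operator of $B_8$. Then $\chi u=G_V[H,\chi]u$. Apply Lemma~\ref{lem:entropy} on finitely many balls contained in $B_7\setminus B_2$. We obtain a set $\mathcal N_L$ of uniformly bounded functions supported in $\overline B_5\setminus B_4$, \emph{depending only on the frozen variables}, such that $\#\mathcal N_L\le e^{C_2L^d}$ and such that for every $u$ there is $f\in\mathcal N_L$ with
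\begin{equation}\label{eq:net}
\|u-v\|_{C^1(B_3)}\le e^{-2L},\qquad v=G_Vf .
\end{equation}
The function $v$ is a solution in $B_4$. By \eqref{eq:born}, its values and first derivatives at points of $B_2$ are tame functions of $V$. If Lemma~\ref{lem:var} is applied to $v$ in a ball contained in $B_2$, then
\begin{equation}\label{eq:Dv}
D_V(G_Vf)\,w=-G_V(wv)=-\psi .
\end{equation}

\textbf{Scales.} Put $r_i=2^{-2^i}$ for $i\ge1$. Let $i_0$ be a large constant. For $x\in\overline B_1$ and $i\ge i_0-1$ set
\[
a_i(x)=-\log M_u(x,r_i),\qquad D_i(x)=a_{i+2}(x)-a_{i+1}(x).
\]
The numbers $a_i(x)$ are nonnegative and nondecreasing in $i$. Let $i\ge i_0$. For one of the radii $r=4^kr_i$, $2\le k<2^{i-2}$, the logarithm of $M_u(x,4r)/M_u(x,r)$ is at most $C2^{-i}(a_i-a_{i-1})$. By \ref{F2},
\begin{equation}\label{eq:index}
M_u(x,2s)\le\exp\big(C+C2^{-i}(a_i(x)-a_{i-1}(x))\big)M_u(x,s),\qquad s\le8r_i .
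\end{equation}
In particular, there is a constant $\Gamma\ge1$ with
\begin{equation}\label{eq:growth}
a_{i+1}(x)\le\Gamma\,(a_i(x)+2^i).
\end{equation}
Let $\Theta$ be a large constant. We call a pair $(x,i)$ with $i\ge i_0$ \emph{$L$-steep} if
\begin{equation}\label{eq:steep}
a_{i+2}(x)\le L,\qquad D_i(x)\ge\tfrac14D_{i-1}(x),\qquad D_i(x)\ge\Theta\,(2^i+\log L).
\end{equation}

\begin{proposition}\label{prop:pack}
If $i_0$ and $\Theta$ are large enough, there is $C_3$ such that, almost surely, the following holds for all large integers $L$ and all $u$. Let $\mathcal F$ be a family of $L$-steep pairs which contains, for each $i$ and each dyadic cube of side $r_i$, at most one pair $(x,i)$ with $x$ in that cube. Then
\[
\sum_{(x,i)\in\mathcal F}2^{-i(d-1)}D_i(x)^d\le C_3L^d .
\]
\end{proposition}

\begin{proof}
Divide $\mathcal F$ into $2^{d+1}$ subfamilies. We may then assume that all levels $i$ have the same parity, and that points of the same level $i$ are at distance at least $r_i$. We use a small parameter $\kappa>0$. The constants $C$ in this proof do not depend on $\kappa$, $\Theta$, $i_0$.

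\emph{Step 1: labels.} To $(x,i)\in\mathcal F$ we attach the label $(i,y,p,D)$. Here $y$ is a point of $(r_{i+2}/2d)\Z^d$ nearest to $x$, $p=\lceil a_{i+1}(x)\rceil$, and $D=\lfloor a_{i+2}(x)\rfloor-p$. Thus
\[
p+D\le L,\qquad D\ge\tfrac12D_i(x)\ge\tfrac\Theta2(2^i+\log L).
\]
Put $r=2r_{i+1}$ and $B'=B(y,r_{i+2}/2)$. By \eqref{eq:index} and \eqref{eq:steep}, the function $v$ in \eqref{eq:net} satisfies
\begin{equation}\label{eq:label}
M_v(y,r)\ge\tfrac12e^{-p},\qquad M_v(y,4r)\le e^{C2^{-i}D}M_v(y,r),\qquad\sup_{B'}|v|\le2e^{-p-D}.
\end{equation}
Set $m=\kappa2^{-i}D$ and $n=\lceil m^{d-1}\rceil$. We take $\Theta\ge2/\kappa$, so that $m\ge1$. The \emph{weight} $nD$ of the label satisfies
\begin{equation}\label{eq:weight}
\kappa^{d-1}2^{-i(d-1)}D^d\le nD\le2L^d .
\end{equation}

Now fix $f\in\mathcal N_L$ and a family of labels with the above parity and separation properties, of total weight at most $L^{d+1}$. We estimate the probability that $v=G_Vf$ satisfies \eqref{eq:label} for all these labels.

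\emph{Step 2: test points.} Consider one label $(i,y,p,D)$. Let $Z$ be $B'$ with the balls $B(y',2r_{i'+1})$ of all labels of level $i'>i$ removed. We have $i'\ge i+2$ and $r_{i'+1}=r_{i'}^2$, and the centres of level $i'$ are $r_{i'}/2$-separated. So the removed proportion of $B'$ is at most $C\sum_{i'\ge i_0}r_{i'}^d\le1/2$.

By Lemma~\ref{lem:slow} after scaling, there is an $n$-dimensional space $S$ of solutions in $B(y,r)$ with $M_s(y,r)\le e^{Cm}M_s(y,r/4)$. By \ref{F2}, every $s\in S$ satisfies
\[
M_s(y,r)\le e^{Cm2^i}\sup_{B'}|s|,\qquad M_s(y,r_{i+2})\le e^{Cm}\sup_{B'}|s| .
\]
Let $Y$ be a maximal $e^{-C'm}r_{i+2}$-separated subset of $Z$, with $C'$ a large constant. This set depends only on the labels, and $\#Y\le e^{Cm}$. By \ref{F1} and the gradient estimate, $\sup_{B'}|s|\le e^{Cm}\max_Y|s|$ on $S$.

Choose $y_1,\dots,y_n\in Y$ maximizing the modulus of the interpolation determinant of $S$. The basis $s_b$ defined by $s_b(y_a)=\delta_{ab}$ is bounded by $1$ on $Y$, so $M_{s_b}(y,r)\le e^{Cm2^i}=e^{C\kappa D}$. Apply Lemma~\ref{lem:var} to $v$ and $s_b$. It gives functions $\psi_b$ and $K$-variations $w_b$ with
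\[
K=\exp\big(p+C2^{-i}D+C2^i+C\kappa D\big).
\]
Put $\epsilon=2e^{-p-D}$. Fix $\kappa$ small, then $i_0$ and $\Theta$ large, so that
\begin{equation}\label{eq:gain}
L^{d+6}\,\#Y\,\epsilon K\le\exp\big(-D+CD(\kappa+2^{-i_0}+\Theta^{-1})\big)\le e^{-D/2}.
\end{equation}
In particular $K\le e^L$.

\emph{Step 3: probability of a family.} Collect the points $y_a$ and the functions $\psi_b$ of all the labels. A function $\psi_b$ vanishes at the test points of every other label of the same or of a lower level. For the same level this follows from the separation, and for lower levels from the definition of $Z$. Hence $(\psi_b(y_a))$ is block triangular with identity blocks on the diagonal.

By \eqref{eq:Dv}, Lemma~\ref{lem:ball} applies to the functionals $(G_Vf)(y_a)$. Sum over the possible choices of the $y_a$ and use \eqref{eq:gain}. The probability that \eqref{eq:label} holds for the whole family is at most $\prod e^{-nD/2}$, the product being over the labels.

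\emph{Step 4: union bound.} Put $C_*=4C_2+4$. A family of total weight at least $C_*L^d$ contains a subfamily of weight between $C_*L^d$ and $(C_*+2)L^d$. Since $2^i+\log L\le2D/\Theta$, there are at most $e^{CD/\Theta}\le e^{D/8}$ possible labels with a given value of $D$. The probability that some $u$ produces a family of weight at least $C_*L^d$ is therefore at most
\[
e^{C_2L^d}\,e^{-C_*L^d/4}\prod_{\text{all labels}}\big(1+e^{-D/4}\big)\le Ce^{-L^d}.
\]
This bound is uniform in the frozen variables. The Borel--Cantelli lemma and \eqref{eq:weight} finish the proof.
\end{proof}

The second estimate concerns points where $u$ is much smaller than on a small surrounding ball.

\begin{proposition}\label{prop:points}
There are $\eta\in(0,1)$ and $C_4$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, for all large integers $L$, all $u$ and all $i\ge i_0$ with $2^i\le\eta L$, the set
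\[
\{x\in\overline B_1\ ;\ a_i(x)\le\eta L,\ |u(x)|+|\nabla u(x)|\le e^{-L}\}
\]
meets at most $C_4L^{d-1}$ dyadic cubes of side $r_i$.
\item Let $E\subset\overline B_1$ be fixed. Almost surely, the same holds for $\{x\in E\,;\,a_i(x)\le\eta L\}$ whenever $\sup_E|u|\le e^{-L}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=2dr_i$ and $n=\lceil(4C_2+4)L^{d-1}\rceil$. If $C_4$ is large and the conclusion fails, the set contains $n$ points $x$ at mutual distances at least $4r$.

In case (i), replace each $x$ by a nearest point $y$ of $e^{-L}\Z^d$. Let $\theta=(d+\frac12)/(d+1)$. The balls $B(y,r)$ are disjoint, and the function $v$ in \eqref{eq:net} satisfies
\[
|v(y)|+|\nabla v(y)|\le Ce^{-\theta L},\qquad M_v(y,r)\ge\tfrac12e^{-\eta L},\qquad M_v(y,4r)\le2.
\]
On a ball of small fixed radius around $y$ there are $d+1$ solutions, bounded by $C$, whose $1$-jets at $y$ form the canonical basis of $\R^{d+1}$. Indeed, after scaling such a ball, solutions with affine boundary values are $C^1$-close to affine functions near the centre. Lemma~\ref{lem:var} turns them into $K$-variations with $K=e^{C\eta L}$. By \eqref{eq:Dv}, the corresponding matrix for the $n(d+1)$ functionals $v(y),\partial_jv(y)$ is minus the identity.

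Apply Lemma~\ref{lem:ball}, and sum over $i$, $f$ and the points $y$. The probability of failure is at most
\[
L\,e^{C_2L^d}\Big(Ce^{dL}\big(CL^{d+6}e^{-\theta L+C\eta L}\big)^{d+1}\Big)^n\le L\,e^{C_2L^d-nL/4}\le Le^{-L^d},
\]
if $\eta$ is small and $L$ is large.

In case (ii), mark in advance one point of $E$ in each dyadic cube of side $r_i$ meeting $E$, and replace $x$ by the marked point $y$ of its cube. There are at most $Ce^{d\eta L}$ choices for $y$, and $|v(y)|\le2e^{-L}$. We use only the functionals $v(y)$. Each point again contributes a factor at most $e^{-L/4}$. The Borel--Cantelli lemma applies in both cases.
\end{proof}

\subsection{Sets of positive capacity}

\begin{proof}[Proof of Theorem \ref{thm:main} (i) and (ii)]
Cover $\cK$ by finitely many balls $\overline B_1$ as above. Since the capacity is subadditive, we may assume $E\subset\overline B_1$. Fix a potential for which Proposition~\ref{prop:pack} and the relevant part of Proposition~\ref{prop:points} hold for $L\ge N_0$, with $N_0\ge1$. By \ref{F3}, there is a probability measure $\mu$ on $E$ with $c\le\cE(\mu)\le C\Capa(E)^{-1/(d-1)}$. The sums $\sum_{\ell(Q)=2^{-j}}\mu(Q)^q$ are nonincreasing in $j$, so
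\begin{equation}\label{eq:energy}
\sum_{i\ge1}2^i\sum_{\ell(Q)=r_i}\mu(Q)^q\le2\,\cE(\mu).
\end{equation}

Let $\sup_\Omega|u|=1$ and $N=\max(N_0,-\log\sup_\cK|u|)$. By \ref{F1}, $a_{i_0+1}\le CN$ on $\overline B_1$. Let $\epsilon$ denote $\sup_E(|u|+|\nabla u|)$ in case (i) and $\sup_E|u|$ in case (ii). Put $\eta_2=\eta/(4\Gamma)$ and $\eta_1=\eta_2/(8\Theta)$. Consider an integer $L$ with
\begin{equation}\label{eq:range}
C_5N\le L\le\log(1/\epsilon),
\end{equation}
where $C_5$ is large. In particular $a_{i_0+1}\le\eta_2L$. Let $I=I(L)$ be the largest integer with $2^I\le\eta_1L$, and let $X=\{x\in E\,;\,a_I(x)\le\eta L\}$. We show that each such $L$ uses a fixed amount of the sum \eqref{eq:energy}.\smallskip

\emph{Case 1: $\mu(X)\ge1/2$.} By Proposition~\ref{prop:points}, $X$ meets at most $C_4L^{d-1}$ cubes of side $r_I$. H\"older's inequality gives
\begin{equation}\label{eq:case1}
2^I\sum_{\ell(Q)=r_I}\mu(Q)^q\ge c\,2^I/L\ge c .
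\end{equation}

\emph{Case 2: $\mu(E\setminus X)>1/2$.} Let $x\in E\setminus X$. Let $i_2$ be the largest index with $a_{i_2+2}(x)\le\eta L$. Then $i_2+2<I$, and \eqref{eq:growth} gives
\[
a_{i_2+2}(x)\ge\eta L/\Gamma-\eta_1L\ge3\eta_2L .
\]
Let $i_1\ge i_0$ be the smallest index with $a_{i_1+2}(x)>\eta_2L$. Then
\[
\Sigma:=\sum_{i=i_1}^{i_2}D_i(x)\ge2\eta_2L,\qquad D_{i_1-1}(x)\le a_{i_1+1}(x)\le\eta_2L\le\Sigma/2 .
\]
The terms with $D_i<D_{i-1}/4$ contribute at most $3\Sigma/8$. The terms with $D_i<\Theta(2^i+\log L)$ contribute at most $\Theta(\eta_1L+I\log L)\le\Sigma/8$. So the $L$-steep pairs contribute at least $\eta_2L$.

For a cube $Q$ of side $r_i$, let $Q^L$ be the set of $x\in Q\cap E$ such that $(x,i)$ is $L$-steep and $\eta_2L<a_{i+2}(x)\le\eta L$. If $Q^L\ne\emptyset$, choose $x_Q\in Q^L$ with $D_i(x_Q)\ge\frac12\sup_{Q^L}D_i$. Integrate the previous bound over $E\setminus X$, and use H\"older's inequality and Proposition~\ref{prop:pack}:
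\[
\frac{\eta_2L}4\le\sum_{i,Q}D_i(x_Q)\,\mu(Q^L)\le(C_3L^d)^{1/d}\Big(\sum_{i,Q}2^i\mu(Q^L)^q\Big)^{1/q}.
\]
Therefore
\begin{equation}\label{eq:case2}
\sum_i2^i\sum_{\ell(Q)=r_i}\mu(Q^L)^q\ge c .
\end{equation}

Now let $L$ run through a geometric progression of ratio $\lceil4\Gamma\rceil$ within \eqref{eq:range}. The indices $I(L)$ are distinct. For a given $Q$ the sets $Q^L$ are disjoint, so $\sum_L\mu(Q^L)^q\le\mu(Q)^q$. By \eqref{eq:energy}, \eqref{eq:case1} and \eqref{eq:case2}, the progression has at most $C\cE(\mu)$ terms. Hence $\log(1/\epsilon)\le e^{C\cE(\mu)}N\le N/\alpha(E)$ if $C_0$ is large, and
\[
\sup_\cK|u|\le e^{N_0}e^{-N}\le e^{N_0}\epsilon^{\alpha(E)} .
\]
In case (i), neither $N_0$ nor the exceptional event depends on $E$.
\end{proof}

\subsection{Necessity of the capacity condition}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
Let $\cE_J$ be the minimum of $\sum_{\ell(Q)\ge2^{-J}}\mu(Q)^q$ over probability measures on $E$, and let $\mu_J$ be a minimizer. If a subsequence of $\mu_J$ converges weakly to $\mu$, then $\mu(Q)\le\liminf\mu_J(3Q)$ along it. Hence $\cE(E)\le C\sup_J\cE_J$. By \ref{F3}, it suffices to prove $\alpha\le C/\cE_J$ for every $J$.

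For $\ell(Q)\ge2^{-J}$ put $\rho(Q)=\mu_J(Q)^{q-1}/\cE_J$. Perturbing $\mu_J$ towards a Dirac mass gives the first of the relations
\begin{equation}\label{eq:rho}
\sum_{Q\ni x}\rho(Q)\ge1\quad(x\in E),\qquad\sum_Q\rho(Q)^d=\cE_J^{1-d},\qquad\rho(Q)\le1/\cE_J,
\end{equation}
and the other two are immediate. We only consider cubes meeting $E$. Let $B_Q$ be the ball concentric with $Q$ of radius $4\sqrt d\,\ell(Q)$. If $\widehat Q$ is the parent of $Q$, then $B_Q\subset\frac34B_{\widehat Q}$. Fix $j_0$ such that $B_Q$ is contained in $\Omega$ and has radius at most $r_0$ when $\ell(Q)\le2^{-j_0}$. Since $\alpha<1$, we may assume $\cE_J\ge2(j_0+1)$, which implies $J>j_0$.

Let $L$ be large. Put $t(Q)=0$ if $\ell(Q)=2^{-j_0}$, and $t(Q)=t(\widehat Q)+L\rho(Q)$ for smaller cubes. By \eqref{eq:rho}, $t(Q)\ge L/2$ when $\ell(Q)=2^{-J}$.

We partition the solutions with $\sup_\Omega|u|\le1/2$ so that two solutions in the same class differ by at most $e^{-t(Q)}$ on every $B_Q$. Treat the cubes in order of decreasing size. To treat $Q$, subtract a representative in each existing class, multiply by $e^{t(\widehat Q)}$, and apply Lemma~\ref{lem:entropy} in $B_{\widehat Q}$. This multiplies the number of classes by at most $e^{C(1+L\rho(Q))^d}$. The final number of classes is at most $\exp(C_J+CL^d\cE_J^{1-d})$, with $C_J$ independent of $L$.

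Take $S$ from Lemma~\ref{lem:slow}, with $\omega=\Omega$, $B\subset\cK$ and $m=C'L/\cE_J$. In the norm of $L^\infty(\Omega)$, the ball of radius $1/2$ in $S$ contains at least $(e^{L/4}/2)^{\dim S}$ points that are $e^{-L/4}$-separated. If the constant $C'$ is large and then $L$ is large, two of them are in the same class. Their normalized difference $s\in S$ satisfies
\[
\sup_\Omega|s|=1,\qquad\sup_\cK|s|\ge e^{-CL/\cE_J},\qquad\sup_E\,(|s|+|\nabla s|)\le C2^Je^{-L/4}.
\]
Insert $s$ in \eqref{eq:P1} and let $L\to\infty$. We get $\alpha\le C/\cE_J$.
\end{proof}

\section{Proof of the spectral estimates}

We prove both parts of Theorem~\ref{thm:heat} together. Adding a constant to $V_0$, we may assume $V\ge0$. The bound of $e^{-tH}$ from $L^2$ to $L^\infty$ and elliptic regularity give
\begin{equation}\label{eq:smooth}
\|e^{-tH}\|_{L^2(\Omega)\to C^{1,\theta}(\overline\Omega)}\le Ct^{-d},\qquad0<t\le1,
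\end{equation}
where again $\theta=(d+\frac12)/(d+1)$. It suffices to treat $\Lambda=4^k$ with $k$ large.

For $u\in\Ran\Pi_\Lambda$ with $\|u\|_2=1$, put
\[
U=(u_j)_{j\ge0},\qquad u_j=(2\Lambda)^{-j}H^ju,\qquad|U|=\sup_j|u_j| .
\]
If $\mathsf S$ denotes the shift $(u_j)\mapsto(u_{j+1})$, then
\begin{equation}\label{eq:U}
-\Delta U=(2\Lambda\mathsf S-V)U,\qquad\|u_j\|_{C^{1,\theta}}\le C\Lambda^d2^{-j}.
\end{equation}

\subsection{A lower bound for the iterates}

\begin{proposition}\label{prop:U}
In each of the two settings of Theorem~\ref{thm:heat}, almost surely there is an integer $C_E$ such that, for all large $k$ and all $u$ as above,
\[
\sup_j\cO(u_j)>e^{-L},\qquad L=C_E\,k2^k .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a lower bound on balls.} The function
\[
\hat u(x,s)=\cosh(s\sqrt H)u(x)=\sum_j\frac{(2\Lambda s^2)^j}{(2j)!}\,u_j(x)
\]
solves $-\Delta_{x,s}\hat u+V\hat u=0$, and $|\hat u(x,s)|\le e^{\sqrt{2\Lambda}}|U(x)|$ for $|s|\le1$. The spectral inequality \cite[Theorem 2.3]{LBM} gives $\sup_B|u|\ge e^{-C\sqrt\Lambda}$ on balls $B\subset\Omega$ of a fixed radius. Apply \ref{F2} to $\hat u$ in dimension $d+1$. For all $z$ near $E$ and all small $\rho$ we obtain
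\begin{equation}\label{eq:low}
\sup_{B(z,\rho)}|U|\ge\rho^{\,p\sqrt\Lambda},
\end{equation}
provided that the integer $p$ is large, depending on $V$ and $E$.

\emph{Step 2: the bad event.} Fix an integer $p$. With a small constant $c_0$ and a large integer $C_p$, put
\[
L=C_pk2^k,\qquad n=L^{d+2},\qquad R=c_0\Lambda^{-1/2},\qquad r=\Lambda^{-p-d-3}.
\]
For large $k$ we have $L\le\Lambda$. Given $x_0\in(R/d)\Z^d$ with $B(x_0,8R)\subset\Omega$, we now write $B_l=B(x_0,lR)$.

Let $\mathcal A_{p,k}$ be the event that there are $u$, $x_0$ and $n$ points $x\in B_1$ with the following properties. The bound \eqref{eq:low} holds for $z\in B_2$ and $\rho\le R$. The points are $\Lambda^{-p}$-separated. In case (i), $|u_j(x)|+|\nabla u_j(x)|\le e^{-L}$ for all $j$. In case (ii), $|u_j(x)|\le e^{-L}$ for all $j$, and the points belong to a $\Lambda^{-p}$-separated subset of $E$ of maximal cardinality, fixed in advance.

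The set $E$ contains at least $\Lambda^{p\delta}$ points that are $\Lambda^{-p}$-separated, and it is covered by $C\Lambda^{d/2}$ balls $B_1$. So if $p$ is large and the proposition fails at a large $k$ with $C_E=C_p$, then $\mathcal A_{p,k}$ occurs. It suffices to prove $\sum_k\mathbb P(\mathcal A_{p,k})<\infty$ for each $p$.

\emph{Step 3: a net.} Fix $x_0$ and condition on the $\xi_Q$ with $Q\not\subset B_2$. Let $\Phi$ be the fundamental solution of $-\Delta$, and let $\chi\in C_c^\infty(B_5)$ be a standard cutoff equal to $1$ on $B_4$. By \eqref{eq:U},
\[
\chi U=\mathcal G_V\big(-[\Delta,\chi]U\big)\ \text{ in }B_8,\qquad\mathcal G_Vf=\sum_{l\ge0}\mathcal T^l(\Phi*f),\qquad\mathcal Tg=\Phi*\big(1_{B_8}(2\Lambda\mathsf S-V)g\big).
\]
The norm of $\mathcal T$ on $L^\infty(B_8;\ell^\infty)$ is at most $Cc_0^2$. For $x,y\in B_8$ and $a\in\{1,2\}$ we have
\[
\int_{B_8}|x-z|^{a-d}|z-y|^{2-d}dz\le CR^2|x-y|^{a-d}.
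\]
Hence $\mathcal G_V$ has the kernel $\Phi(x-y)\mathrm{Id}+\mathcal R(x,y)$, where
\begin{equation}\label{eq:R}
|\mathcal R(x,y)|+|x-y|\,|\nabla_x\mathcal R(x,y)|\le Cc_0^2|x-y|^{2-d}.
\end{equation}

Each $u_j$ is the trace at $s=0$ of $\cosh(s\sqrt H)u_j$. This is a solution in $d+1$ variables, bounded by $C\Lambda^d$ for $|s|\le R$, and its equation is frozen outside $B_2$. Apply Lemma~\ref{lem:entropy} in dimension $d+1$, with precision $e^{-3L}$, to each $j\le4L$. The components with $j>4L$ are $O(\Lambda^d2^{-4L})$, and we discard them. We obtain a set of at most $e^{CL^{d+2}}$ functions $f$, depending only on the frozen variables and bounded by $\Lambda^C$, such that for every $u$ one of them satisfies
\[
\|U-U^f\|_{C^1(B_2)}\le e^{-2L},\qquad U^f=\mathcal G_Vf .
\]
The components $U^f_j$ vanish for $j>4L$. Their values and first derivatives in $B_2$ are tame, and $(D_VU^f)w=-\mathcal G_V(wU^f)$.

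\emph{Step 4: variations.} In case (i), move each point $x$ to a nearest point of $e^{-L}\Z^d$, and put $\nu=d+1$ and $J_xg=(g(x),r\nabla g(x))$. In case (ii), put $\nu=1$ and $J_xg=g(x)$. In both cases $|J_xU^f_j|\le\Lambda^Ce^{-\theta L}$ for all $j$.

The vector $\iota(z)=r^{d-2}J_x\Phi(\cdot-x-rz)\in\R^\nu$ depends only on $z$, and these vectors span $\R^\nu$ for $0<|z|<1/2$. So we can fix such points $z_1,\dots,z_\nu$, linear forms $\lambda_1,\dots,\lambda_\nu$ and $0<c_1<\frac12\min|z_b|$ with
\begin{equation}\label{eq:iota}
|\lambda_a\iota(z)-\delta_{ab}|\le\frac1{10\nu}\qquad\text{for }|z-z_b|\le c_1 .
\end{equation}

Let $\eta>0$ be small, and take $C_p$ large in terms of $p$ and $\eta$. By \eqref{eq:low}, for each pair $(x,b)$ there are $y\in B(x+rz_b,c_1r/2)$ and $j=j(x,b)\le4L$ with
\[
|U^f_j(y)|=|U^f(y)|\ge e^{-\eta L}.
\]
Take a dyadic cube $Q\ni y$ of side comparable to $e^{-2\eta L}$. Then $|U^f-U^f(y)|\le|U^f(y)|/\Lambda$ on $Q$. Define
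\[
w_{x,b}=-\frac{r^{d-2}\,\phi_Q}{U^f_j(y)\int\phi_Q},\qquad F^{x,b}=\lambda_b\,J_xU^f_{j(x,b)} .
\]
Each $2w_{x,b}$ is a $K$-variation in $B_2$ with $K=e^{C\eta L}$.

Compare the matrix $(DF^{x,a}w_{x',b})$ with the identity, row by row. By \eqref{eq:iota} and \eqref{eq:R}, the errors with $x'=x$ add up to at most $1/5+Cc_0^2+C/\Lambda$. The entries with $x'\ne x$ add up in modulus to at most $Cn(r\Lambda^p)^{d-2}\le C/\Lambda$; here we use $d\ge3$. If $c_0$ is small and $k$ is large, the total is at most $1/2$. All eigenvalues then have modulus at least $1/2$. With the variations $2w_{x,b}$, the determinant has modulus at least $1$.

\emph{Step 5: conclusion.} Apply Lemma~\ref{lem:ball}, and sum over the positions of the points and the indices $j(x,b)$. In case (i), each point contributes a factor at most
\[
Ce^{dL}\big(\Lambda^Ce^{-\theta L+C\eta L}\big)^{d+1}\le e^{-L/4}.
\]
In case (ii), the factor is at most $\Lambda^{pd+C}e^{-\theta L+C\eta L}\le e^{-L/4}$. Summing over $f$ and $x_0$ gives
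\[
\mathbb P(\mathcal A_{p,k})\le C\Lambda^{d/2}\exp\big(CL^{d+2}-L^{d+3}/4\big),
\]
which is summable in $k$.
\end{proof}

\subsection{Spectral estimates and observability}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
Let $L=L_k$ be as in Proposition~\ref{prop:U}, and put $\tau=\tau_k=L/\Lambda$. We claim that, for a large constant $C_*$ and all large $k$,
\begin{equation}\label{eq:dyn}
\|u\|_2\le e^{C_*L}\int_0^\tau\cO(e^{-tH}u)\,dt\qquad\forall u\in\Ran\Pi_\Lambda .
\end{equation}
This gives \eqref{eq:spec}.

Suppose that \eqref{eq:dyn} fails for some $u$ with $\|u\|_2=1$. For $x\in E$, let $g(t)$ be $e^{-tH}u(x)$ or, in case (i), also one of its first derivatives in $x$. This function is entire, and $|g|\le C\Lambda^de^{2L}$ for $|t|\le2\tau$. It is at most $2\tau^{-1}e^{-C_*L}$ in modulus on half of $[0,\tau]$. If $C_*$ is large, the two constants theorem gives $|g|\le e^{-2L}$ for $|t|\le\tau$. By Cauchy's inequalities,
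\[
(2\Lambda)^{-j}|g^{(j)}(0)|\le j!\,(2L)^{-j}e^{-2L}\le e^{-2L},\qquad j\le2L .
\]
So $\cO(u_j)\le Ce^{-2L}$ for $j\le2L$. For $j>2L$, \eqref{eq:U} gives $\cO(u_j)\le C\Lambda^d4^{-L}$. This contradicts Proposition~\ref{prop:U}.

We finish with Miller's telescoping form \cite{Mil} of the argument of \cite{LR}. Let $y(t)=e^{-tH}y_0$ and $b=4C_*+1$, and put $t_k=(b+1)\sum_{l\ge k}\tau_l$. By \eqref{eq:smooth}, for $t\ge t_{k+1}+b\tau_k$,
\[
\|(1-\Pi_\Lambda)y(t)\|_{C^1(\overline\Omega)}\le C\Lambda^de^{-bL_k}\|y(t_{k+1})\|_2 .
\]
Apply \eqref{eq:dyn} to $\Pi_\Lambda y(t_{k+1}+b\tau_k)$. Since $\|y(t)\|_2$ is nonincreasing and $L_{k+1}\le4L_k$, we obtain for large $k$
\[
e^{-C_*L_k}\|y(t_k)\|_2\le\int_{t_{k+1}}^{t_k}\cO(y(t))\,dt+e^{-C_*L_{k+1}}\|y(t_{k+1})\|_2 .
\]
Sum over $k\ge k_0$, where $k_0$ is the smallest admissible index with $t_{k_0}\le T$. As $t_k$ is comparable to $k2^{-k}$, we have $L_{k_0}\le CT^{-1}\log^2(2/T)$. This proves \eqref{eq:obs}.
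\end{proof}

\end{document}
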